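\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\rr}{\mathsf r}
\newcommand{\qq}{\mathsf q}
\newcommand{\ff}{\mathsf f}
\newcommand{\PP}{\mathsf P}
\newcommand{\NN}{\mathsf N}
\newcommand{\ee}{\mathsf e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{Accelerating shocks generate a stable amplitude blowup\\ for the compressible Euler equations without symmetry}
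\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We exhibit an amplitude singularity of the two- and three-dimensional compressible Euler equations that is stable under all small smooth perturbations. The model is the planar counterpart of Guderley's imploding shock: the self-similar solution of Gandel'man, Frank-Kamenetskii and Sakurai, in which a strong shock runs into the edge of a gas whose density vanishes like the $n$-th power of the depth. Let $\frac43\le\gamma\le2$ and $0<n\le3$. We perturb the shock front, the flow behind it, the flow ahead of it and the vacuum boundary. No symmetry is imposed and no parameter is tuned. We prove that the front stays smooth until it first touches the vacuum. At that moment velocity and temperature become infinite, with the universal self-similar exponent and profile.
\end{abstract}

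\tableofcontents

\section{Introduction}

Guderley's imploding shock \cite{Gud} is the standard example of \emph{cumulation}: a flow with bounded data in which velocity and temperature become infinite in finite time. Its exponent is selected by regularity at a sonic point, and solutions of this kind are expected to describe the last stage of a large class of flows \cite{ZR}. The profile was constructed by Jang, Liu and Schrecker \cite{JLS}. Cialdea, Shkoller and Vicol \cite{CSV} asked for its basin of attraction and showed that it contains classical, shock-free radial data. Cialdea \cite{Cia} has since proved stability under radial perturbations for $d=3$ and $1<\gamma\le\frac53$. Outside radial symmetry, however, mode computations indicate that the converging shock is unstable \cite{Bru,GBB}.

Other known amplitude singularities also require special data. The smooth implosions of \cite{MRRS,BCG} are stable up to finite codimension \cite{MRRS2,CGSS}, and they are unstable to shock formation \cite{CRS}. The implosions of \cite{ChSV} are stable subject to conditions on the data, which include the vanishing of the pressure at the center. Shock formation is stable without symmetry \cite{Chr,BSV}, but there the solution stays bounded. In the physics literature, Zababakhin argued that unbounded cumulation is always unstable \cite{Zab}. This leaves a basic question.

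\begin{quote}
\emph{Is there a self-similar Euler flow with unbounded amplitude whose basin of attraction is open, with no symmetry assumption?}
\end{quote}

We show that the answer is yes for a gas bounded by vacuum. The flow is another classical self-similar solution of the second kind, in which a shock arrives at the surface of a star \cite{GF,Sak,ZR}. Like Guderley's solution, it consists of an infinitely strong shock moving into cold gas, followed by a subsonic layer and a sonic point. The shock is accelerated by the decreasing density instead of by geometric focusing. As far as we know, this is the first amplitude blowup for the multi-dimensional Euler equations with positive pressure in the gas that is proved to be stable with neither a symmetry nor a codimension restriction.

\subsection{The Euler equations}
Let $d\in\{2,3\}$, and write points as $(y,z)\in\R\times\T^{d-1}$. We call $y$ the depth. Where the flow is smooth, the Euler equations for an ideal gas read
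\begin{equation}\label{euler}
D_t\rho+\rho\dv u=0,\qquad \rho D_tu+\nabla p=0,\qquad D_tp+\gamma p\dv u=0,
\end{equation}
where $D_t=\p_t+u\cdot\nabla$. The sound speed is $c=(\gamma p/\rho)^{1/2}$, and $K=p\rho^{-\gamma}$ is transported. Throughout the paper
\[
\tfrac43\le\gamma\le2,\qquad 0<n\le3 .
\]
This range contains the polytropic atmospheres $n=\frac1{\gamma-1}$ with $\gamma=\frac53,\frac75,\frac43$.

\subsection{Regular shock solutions}
A shock is supersonic relative to the gas ahead of it. That gas therefore evolves independently, and we treat its motion as given.

\begin{definition}[\textsl{Ambient flow}]
An ambient flow is a solution $(\rho^-,u^-,p^-)$ of \eqref{euler} on $\{0<y-\Upsilon(t,z)<4,\ -3\le t\le1\}$, with $p^->0$ and $\rho^-=(y-\Upsilon)^n\varrho$, such that $\Upsilon$, $\varrho$, $u^-$ and $(c^-)^2$ are $C^\infty$ up to the boundary. The surface $y=\Upsilon$ is the edge of the gas.
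\end{definition}

The shock is a graph $y=\Upsilon+h(t,z)$ with $h>0$. We put
\[
x=\frac{y-\Upsilon}{h}-1,\qquad S=-\p_th ,
\]
so that the shocked gas lies in $x>0$. Let $\nu$ be the unit normal pointing into the shocked gas. Let $\mathfrak m$ be the normal velocity of the ambient gas relative to the front, and let $\varsigma=(c^-/\mathfrak m)^2$. The Rankine--Hugoniot and Lax conditions say that $\mathfrak m>c^-$ and that, at $x=0^+$,
\begin{equation}\label{RH}
\rho=\frac{(\gamma+1)\rho^-}{\gamma-1+2\varsigma},\qquad
u=u^--\frac{2(1-\varsigma)}{\gamma+1}\,\mathfrak m\,\nu,\qquad
p=p^-+\frac{2(1-\varsigma)}{\gamma+1}\,\rho^-\mathfrak m^2 .
\end{equation}

\begin{definition}[\textsl{Regular shock solution}]
A regular shock solution in the layer $0\le x\le L$ consists of a smooth front $h>0$ and a solution of \eqref{euler} that is $C^\infty$ on the closed layer, has $\rho,p>0$, and satisfies \eqref{RH}. Smooth initial data are \emph{compatible} if their formal Taylor series in time satisfies \eqref{RH} to all orders.
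\end{definition}

In our solutions every wave family leaves the layer through $x=L$. The flow in the layer is thus determined by the ambient flow and by the data in the layer.

We use the local theory of Majda \cite{Maj}, with persistence of regularity as in M\'etivier \cite{Met}. It applies because ideal-gas shocks of finite Mach number are uniformly stable. It gives an integer $s_0$ with the following property.
\begin{itemize}
\item[(LT)] Compatible piecewise $C^\infty$ data with one Lax shock generate a unique piecewise $C^\infty$ solution. The time of existence is bounded below in terms of the $C^{s_0}$ norms of the states and of the front, and of lower bounds for the density, the pressure and the shock strength.
\end{itemize}
By finite speed of propagation, (LT) is only needed near the layer, where the ambient gas is away from vacuum.

\subsection{The self-similar breakout solution}\label{sec:ss}
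Consider a one-dimensional flow with the cold ambient state $(\rho^-,u^-,p^-)=(y^n,0,0)$. Set
\[
\tau=-\log h,\qquad \hat\mu=\frac{d\log S}{d\tau},\qquad
(\rho,u,p)=(h^n\hat\rho,\ S\hat u,\ h^nS^2\hat p).
\]
With $\hat D=\p_\tau+(1+x+\hat u)\p_x$, the equations \eqref{euler} and \eqref{RH} become
\begin{equation}\label{hat}
\begin{gathered}
\hat D\hat\rho+\hat\rho\hat u_x=n\hat\rho,\qquad
\hat D\hat u+\hat p_x/\hat\rho=-\hat\mu\hat u,\qquad
\hat D\hat p+\gamma\hat p\hat u_x=(n-2\hat\mu)\hat p,\\
(\hat\rho,\hat u,\hat p)|_{x=0}=\big(\tfrac{\gamma+1}{\gamma-1},-\tfrac2{\gamma+1},\tfrac2{\gamma+1}\big).
\end{gathered}
\end{equation}
Proposition \ref{prop:1d} provides a smooth steady solution $(\bar\rho,\bar u,\bar p)(x)$ with a constant $\hat\mu=\mu\in(0,\frac34)$. The corresponding flow has
\[
S=h^{-\mu},\qquad h=\big((1+\mu)(-t)\big)^{\frac1{1+\mu}} .
\]
We call it the \emph{unperturbed solution}. It has $h=1$ at $t_0=-\frac1{1+\mu}$, and it blows up at $t=0$.

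\subsection{Statement of the main theorem}
Let $\ee=(1,-\nabla_z\Upsilon)$ be the normal to the edge of the gas, and let $\varrho_0=\varrho|_{y=\Upsilon}$.

\begin{theorem}\label{thm}
Let $d\in\{2,3\}$, $\frac43\le\gamma\le2$ and $0<n\le3$. There exist $L,\delta>0$ and an integer $N_*$ such that for every $\eps>0$ there is $\eta>0$ with the following property. Take any ambient flow, and any compatible data $h_{\rm in}(z)$, $(\rho_{\rm in},u_{\rm in},p_{\rm in})(x,z)$ in the layer at time $t_0$, such that
\[
\big\|(\Upsilon,\varrho-1,u^-,(c^-)^2)\big\|_{C^{N_*}}
+\big\|\big(h_{\rm in}-1,\ \rho_{\rm in}-\bar\rho,\ u_{\rm in}-(\bar u,0),\ p_{\rm in}-\bar p\big)\big\|_{C^{N_*}}\le\eta .
\]
Then there is a time $T_*$, with $|T_*|\le\eps$, for which the following statements hold.
\begin{enumerate}
\item \textsl{Regular evolution.} There is a unique regular shock solution in the layer for $t_0\le t<T_*$. It satisfies $|h^\mu S-1|\le\eps$ and $|\nabla_zh|\le\eps h^{\frac{1-\mu}2}$.
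\item \textsl{Universal profile.} At every point of the layer,
\begin{equation}\label{univ}
\Big|\frac{\rho}{\varrho_0h^n}-\bar\rho(x)\Big|
+\Big|\frac{|\ee|\,u}{S}-\bar u(x)\frac{\ee}{|\ee|}\Big|
+\Big|\frac{|\ee|^2p}{\varrho_0h^nS^2}-\bar p(x)\Big|\le\eps h^\delta .
\end{equation}
\item \textsl{Breakout.} As $t\uparrow T_*$, the function $h(t,\cdot)$ converges uniformly to a limit with a nonempty zero set $\mathcal K$. For $z\in\mathcal K$, the ratio $h(t,z)^{1+\mu}/(T_*-t)$ has a positive limit.
\item \textsl{Blowup.} With maxima taken over the layer,
\[
\max|u(t)|\simeq\max c(t)\simeq(T_*-t)^{-\frac{\mu}{1+\mu}} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}[\textsl{The admissible data}]
An explicit ambient flow is
\[
\Upsilon=-\tfrac12gt^2,\quad u^-=(-gt,0),\quad \rho^-=(y-\Upsilon)^n,\quad p^-=\tfrac g{n+1}(y-\Upsilon)^{n+1},
\]
with $g>0$ small. In the accelerated frame this is an atmosphere at rest under gravity. For $n=\frac1{\gamma-1}$ it is isentropic and has a physical vacuum boundary, a class for which the initial value problem is well posed \cite{CS,JM}. The theorem allows every nearby ambient flow.

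Compatibility is necessary for any piecewise smooth solution with a single shock, and it constrains only the jets of the data on the front. One may choose the Taylor series of $h$ at $t_0$ freely, read off the $x$-derivatives of the data at $x=0$ from the equations, and apply Borel's lemma.
\end{remark}

\begin{remark}[\textsl{Scope}]
The vacuum boundary is essential to the mechanism. Velocity and temperature blow up, while density and pressure at the front tend to zero, so this is not an implosion. The data already contain a shock. We make no claim about the flow below the layer, which cannot influence the singularity, or about times after $T_*$.
\end{remark}

\begin{remark}[\textsl{Why corrugation does not destroy the singularity}]
Accelerating shocks amplify long corrugations \cite{Che}, and a shock that reaches the surface obliquely is expected to attain only a finite speed \cite{MLR}. Neither effect acts before $T_*$. Heuristically, if the front above $z$ would break out at time $T(z)$, then its slope is about $|\nabla T|h^{-\mu}$, which grows. Before the first breakout we have $T(z)-\min T\lesssim h^{1+\mu}$. For a $C^2$ function this forces $|\nabla T|\lesssim h^{\frac{1+\mu}2}$. The slope therefore decays, because $\mu<1$.
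\end{remark}

\section{Strategy of the proof}
At a point where the front has depth $h$, the natural length in the $y$ direction is $h$ and the natural time is $h^{1+\mu}$. We show that the solution varies in $z$ only on the much longer scale
\[
\ell=h^{\frac{1+\mu}2}.
\]
Transverse derivatives then enter the equations with the small factor $h/\ell$.

\subsection{Step 1: Stability in one dimension}
The normalization \eqref{hat} removes the modes generated by time translation and scaling. In Section \ref{sec:1d} we prove that what remains decays, also in the presence of source terms. We use sup-norm estimates for differentiated Riemann variables. Such variables are classical \cite{CYZ}, and Cialdea \cite{Cia} used them in this way for Guderley's shock, with a computer-assisted verification. Here the profile solves a scalar equation, and the required inequalities can be checked by hand.

\subsection{Step 2: A high-order estimate}
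In Section \ref{sec:high} we prove that $N$ scaled derivatives of the perturbation grow at most like $h^{-\Gamma}$, with $\Gamma$ \emph{independent of $N$}. Majda's estimates cannot give this. The Mach number tends to infinity, and in the limit the uniform Lopatinskii condition fails at glancing frequencies.

We work instead with the wave equation for the pressure, as in Blokhin's method \cite{BT}. Its boundary condition factors into dissipative first-order conditions of the type studied by Higdon \cite{Hig}. One factor degenerates to the Neumann condition, so the entropy and vorticity created at the front are less regular than the pressure. We compensate for this loss by applying one material derivative. Near the sonic point we use the favorable sign known as the red-shift \cite{DR} or repulsivity \cite{MRRS2}.

\subsection{Step 3: From the estimates to the blowup}
In Section \ref{sec:proof} we interpolate between the decay of Step 1 and the growth of Step 2. This idea comes from the work on stable Big Bang formation \cite{FRS}. It controls everything except the slope of the front, which is an unstable mode. We control the slope by Glaeser's inequality \cite{Gla}, using that no part of the front has yet reached the vacuum. This argument replaces the tuning of unstable directions.

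\section{The profile and its stability in one dimension}\label{sec:1d}
Write $V=1+x+\bar u$ and $C=(\gamma\bar p/\bar\rho)^{1/2}$. This section is devoted to the following result.

\begin{prop}\label{prop:1d}
There exist $\mu\in(0,\frac34)$, $0<x_s<L$ and $\delta_0>0$ with the following properties.
\begin{enumerate}
\item The system \eqref{hat} with $\hat\mu=\mu$ has an analytic steady solution on a neighborhood of $[0,L]$. It satisfies $V>0$, $C>V$ on $[0,x_s)$, $C(x_s)=V(x_s)$, and $(V^2-C^2)'>0$ on $[x_s,L]$.
\item Let $0<\delta\le\delta_0$, let $|\tau_0|\le1$, and let $\eps'$ be small. Suppose that on $[\tau_0,\tau_1]\times[0,L]$ the equations and boundary conditions \eqref{hat} hold up to errors whose derivatives of order $\le2$ are bounded by $\eps'e^{-\delta\tau}$. Suppose also that the derivatives of order $\le3$ of
$\cD_1=(\hat\rho-\bar\rho,\hat u-\bar u,\hat p-\bar p,\hat\mu-\mu)$
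are bounded by $\eps'e^{-\delta\tau/2}$. Then $|\cD_1|\lesssim\eps'e^{-\delta\tau}$, uniformly in $\tau_1$.
\end{enumerate}
\end{prop}

\subsection{The differentiated variables}
Set
\[
M^2=\tfrac{\gamma-1}{2\gamma}\in[\tfrac18,\tfrac14],\qquad
\rr=\tfrac{1-M^2}2\le\tfrac7{16},\qquad \qq=\tfrac{1-3M^2}2\in[\tfrac18,\tfrac5{16}] .
\]
The number $M$ is the Mach number behind an infinitely strong shock.

In the mass coordinate $m$, with $I=\rho c$, the one-dimensional equations are $u_t+p_m=0$, $p_t+I^2u_m=0$ and $K_t=0$. Moreover $I$ is a constant multiple of $p^{2\rr}K^{-1/(2\gamma)}$. Let
\[
\p_\pm=\p_t\pm I\p_m,\qquad \beta_\pm=-\frac{p_t\pm Iu_t}p,\qquad e=-\frac I{2\gamma}(\log K)_m .
\]
Then $\p_\pm\log p=-\beta_\mp$, $\p_\pm\log I=-2\rr\beta_\mp\pm e$, and $\p_\pm p_t\pm I\p_\pm u_t=2p_tI_t/I$. Hence
\begin{equation}\label{beta}
\p_\pm\beta_\pm=-\rr\beta_\pm^2-\qq\beta_+\beta_-+\tfrac e2(\beta_+-\beta_-).
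\end{equation}

We write this in normalized form. With $\hat c^2=\gamma\hat p/\hat\rho$, define
\begin{gather*}
e^{(n+1)\xi}=1+(n+1)\int_0^x\hat\rho\,dx',\qquad \Lambda=\hat\rho\hat c\,e^{-(n+1)\xi},\\
A=\gamma\hat u_x+\hat c\,\frac{\hat p_x}{\hat p},\qquad
B=\gamma\hat u_x-\hat c\,\frac{\hat p_x}{\hat p},\qquad
k=-\frac1{2\gamma}\p_\xi\log(\hat p\hat\rho^{-\gamma}).
\end{gather*}
Then $m=h^{n+1}e^{(n+1)\xi}/(n+1)$ and $(A,B,k\Lambda)=\frac hS(\beta_+,\beta_-,e)$. In the variables $(\tau,\xi)$ we have $\frac hS\p_t=\p_\tau+\p_\xi$ and $\frac hSI\p_m=\Lambda\p_\xi$. Therefore
\begin{equation}\label{AB}
\begin{aligned}
(\p_\tau+(1+\Lambda)\p_\xi)A&=-A(1+\hat\mu+\rr A+\qq B)+\tfrac{k\Lambda}2(A-B),\\
(\p_\tau+(1-\Lambda)\p_\xi)B&=-B(1+\hat\mu+\rr B+\qq A)+\tfrac{k\Lambda}2(A-B),\\
(\p_\tau+\p_\xi)\log\Lambda&=-g,\qquad g:=1+\hat\mu+\rr(A+B),\\
(\p_\tau+\p_\xi)k&=0 .
\end{aligned}
\end{equation}
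At the shock, $\Lambda=1/M$ and $Iu/p=-1/M$. Differentiating $p$, $u$ and $K$ along the shock gives, at $\xi=0$,
\begin{equation}\label{ABbc}
(1+M)A=n-2\hat\mu+\frac{\hat\mu}M,\qquad
(1-M)B=n-2\hat\mu-\frac{\hat\mu}M,\qquad
k=M^2n+\frac{\hat\mu}\gamma .
\end{equation}

\subsection{Construction of the profile}
Put $\omega=n-2\mu$, and let $\mu$ range over the interval on which $M^2\omega\le\mu\le M\omega$. On this interval $0<\mu\le n/4$. For a steady solution,
\[
k=\mu+M^2\omega\ge2M^2\omega,\qquad (\log\bar p)_\xi=\frac{A-B}{2\Lambda},
\]
and the pressure equation gives $\frac{A+B}2+\frac{A-B}{2\Lambda}=\omega$. Equivalently,
\begin{equation}\label{Aform}
A=\omega+\frac{\Lambda-1}{\Lambda+1}(\omega-B),\qquad A-B=\frac{2\Lambda}{1+\Lambda}(\omega-B).
\end{equation}
The second and third equations of \eqref{AB} then reduce to
\begin{equation}\label{ode}
(\Lambda-1)\Lambda g\,\frac{dB}{d\Lambda}=\Phi:=\frac{k\Lambda^2}{1+\Lambda}(\omega-B)-B(1+\mu+\rr B+\qq A).
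\end{equation}

Consider the strip $\Lambda\ge1$, $0\le B\le\omega$. There $\Phi_B<0$, $\Phi>0$ for $B=0$, and $\Phi<0$ for $B=\omega$. For $B<\omega$ we also have
\[
\Phi_\Lambda=\frac{\omega-B}{(1+\Lambda)^2}\big(k(\Lambda^2+2\Lambda)-2\qq B\big)>0,
\]
because $3k\ge\frac34\omega>2\qq\omega$. So the planar field $((\Lambda-1)\Lambda g,\Phi)$ has exactly one zero on the edge $\Lambda=1$, and it is a saddle. Its unstable manifold is an analytic graph $B(\Lambda)$ through $\Lambda=1$. The graph depends continuously on $\mu$ and satisfies $0<B<\omega$ for $\Lambda\ge1$. Its slope at $\Lambda=1$ is $\Phi_\Lambda/(g-\Phi_B)>0$. At a later zero of $\Phi$ along the graph we would have $d\Phi/d\Lambda=\Phi_\Lambda>0$. Hence $\Phi>0$, and $B$ is increasing, for all $\Lambda>1$.

The shock condition \eqref{ABbc} requires $B(1/M)=(\omega-\mu/M)/(1-M)$. The right side equals $\omega$ when $\mu=M^2\omega$, and it equals $0$ when $\mu=M\omega$. By the intermediate value theorem the condition holds for some $\mu$ strictly in between. We fix such a $\mu$. Then $\mu<\frac34$.

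We now reconstruct the flow. Solve $\Lambda_\xi=-\Lambda g$ with $\Lambda(0)=1/M$. Define $p$ and $K$ by their logarithmic $\xi$-derivatives and their values at the shock. By \eqref{Aform} and the identity $n-\mu-k=2\rr\omega$, this is consistent with the definition of $\Lambda$.

If $u_t$ is read as $-p_m$, either equation in \eqref{beta} says that the form $-p_m\,dt-I^{-2}p_t\,dm$ is closed. This form is homogeneous of nonzero degree under the self-similar scaling, so it has a homogeneous primitive $u$. The first two relations in \eqref{ABbc} show that $u$ has the correct value at the shock.

We obtain a steady solution of \eqref{hat}, for which $V\xi_x=1$ and $C/V=\Lambda$. Since $\Lambda_\xi<0$, part 1 of the proposition follows. Here $x_s$ is the point where $\Lambda=1$, and $L$ is any slightly larger number.

\subsection{Bounds for the profile}
Let $\Lambda_0=1/M\le\sqrt8$ and $G=1+\mu+\rr\omega$. A prime denotes $d/d\xi$.

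\begin{lemma}\label{lem:prof}
For $1\le\Lambda\le\Lambda_0$ we have $g\ge G$, $\omega\le1.03\,G$, $k\le G/2$, $\qq B\le k\Lambda/2$, and
\begin{align}
\Lambda\big|\tfrac k2(A-B)+B'\big|&\le\frac{\Lambda^2}{1+\Lambda}\,k\omega,\label{lB}\\
\Lambda\big|\tfrac k2(A-B)-A'\big|&\le1.91\,\frac{\Lambda}{1+\Lambda}\,Gg.\label{lA}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Aform}, $\omega\le A\le\frac{2\Lambda}{1+\Lambda}\omega\le1.48\,\omega$. In particular $g\ge G$. Since $n=\omega+2\mu\le3$, we have
\[
G\ge\tfrac53\mu+\big(\tfrac56-\tfrac{M^2}2\big)\omega .
\]
With $\mu\ge M^2\omega$ this gives $G\ge\frac{47}{48}\omega$. With $\mu\le\omega/2$ it gives $G-2k\ge\omega/24$. The inequality $\Phi\ge0$ yields $\qq AB\le\frac{k\Lambda}2A$.

Next,
\[
\frac{\Phi}{\omega-B}=\frac{k\Lambda^2}{1+\Lambda}-\frac{B(1+\mu+\rr B+\qq\omega)}{\omega-B}-\qq B\,\frac{\Lambda-1}{\Lambda+1}.
\]
This vanishes at $\Lambda=1$, and the two subtracted terms increase with $\Lambda$. It is therefore at most $k\big(\frac{\Lambda^2}{1+\Lambda}-\frac12\big)$, and
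\[
0\le-B'=\frac\Phi{\Lambda-1}\le k(\omega-B)\frac{2\Lambda+1}{2(1+\Lambda)} .
\]
Together with \eqref{Aform} this proves \eqref{lB}. Finally, the first equation of \eqref{AB} gives
\[
(1+\Lambda)\big(\tfrac k2(A-B)-A'\big)=\tfrac k2(A-B)+A(1+\mu+\rr A+\qq B).
\]
The right side lies between $0$ and $\frac54Ag$, which proves \eqref{lA}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:1d}}
It remains to prove part 2. Let $\dot A,\dot B,\dot k,\dot\mu,l$ be the deviations of $A,B,k,\hat\mu,\log\Lambda$ from the profile, at equal values of $\xi$. The errors, and all quadratic terms, are $O(\eps'e^{-\delta\tau})$. Up to terms of this size, \eqref{AB} gives
\begin{align*}
(\p_\tau+(1+\Lambda)\p_\xi+d_+)\dot A&=-\big(\tfrac{k\Lambda}2+\qq A\big)\dot B-A\dot\mu+\tfrac\Lambda2(A-B)\dot k+\Lambda\big(\tfrac k2(A-B)-A'\big)l,\\
(\p_\tau+(1-\Lambda)\p_\xi+d_-)\dot B&=\big(\tfrac{k\Lambda}2-\qq B\big)\dot A-B\dot\mu+\tfrac\Lambda2(A-B)\dot k+\Lambda\big(\tfrac k2(A-B)+B'\big)l,\\
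(\p_\tau+\p_\xi)l&=-\rr(\dot A+\dot B)-\dot\mu,\qquad(\p_\tau+\p_\xi)\dot k=0 .
\end{align*}
The coefficients are those of the profile. For $\Lambda\ge1$, Lemma \ref{lem:prof}, $\rr-\qq=M^2$ and $k\ge2M^2\omega$ give
\begin{align*}
d_+&=1+\mu+2\rr A+\qq B-\tfrac{k\Lambda}2\ge G\big(1-\tfrac\Lambda4\big)>0,\\
d_-&=1+\mu+2\rr B+\qq A+\tfrac{k\Lambda}2\ge G+\tfrac k2(\Lambda-1).
\end{align*}
At $\xi=0$, up to the same errors, \eqref{ABbc} gives
\[
l=0,\qquad\dot\mu=-\frac{M(1-M)}{1+2M}\dot B,\qquad\dot k=\frac{\dot\mu}\gamma,\qquad
\dot A=-\frac{(1-2M)(1-M)}{(1+2M)(1+M)}\dot B .
\]

We first estimate on $\{\Lambda\ge1\}$, leaving out the errors and the initial values. Let $\cA=\sup|\dot A|$ and $\cB=\sup|\dot B|$. The boundary conditions and the transport of $\dot k$ give
\[
|\dot\mu|\le0.134\,\cB,\qquad|\dot k|\le0.101\,\cB,\qquad|\dot A|_{\xi=0}\le0.082\,\cB .
\]
Since $d\xi=-d\Lambda/(\Lambda g)$, integrating the equation for $l$ gives
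\[
|l|\le\frac\Xi G\log\frac{\Lambda_0}\Lambda,\qquad\Xi:=0.572\,\cB+0.438\,\cA .
\]

\emph{The bound for $\dot B$.} Its backward characteristics move towards the sonic point and never meet the shock. So $\cB$ is at most the supremum of the source divided by $d_-$. The three contributions are as follows.
\begin{itemize}
\item The $\dot A$ term contributes at most $\frac\Lambda{3+\Lambda}\cA\le0.49\,\cA$.
\item The $\dot\mu$ and $\dot k$ terms together contribute at most $G^{-1}\big(0.134B+0.101\frac{\Lambda^2}{1+\Lambda}(\omega-B)\big)\cB\le0.22\,\cB$.
\item The $l$ term contributes at most $0.31\,\Xi$. This follows from \eqref{lB} and
\[
\frac{\Lambda^2}{1+\Lambda}\log\frac{\Lambda_0}\Lambda\le\frac12\Lambda^{3/2}\log\frac{\Lambda_0}\Lambda\le\frac{\Lambda_0^{3/2}}{3e}\le0.584 .
\]
\end{itemize}

\emph{The bound for $\dot A$.} We drop $d_+$ and integrate the source from the shock against $d\xi/(1+\Lambda)$. The terms without $l$ are bounded by $\big(\frac{0.92\Lambda+0.11\Lambda^2}{1+\Lambda}+\frac\Lambda4\big)G\cB$. They contribute at most
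\[
\cB\int_1^{\sqrt8}\Big(\frac{0.81}{(1+\Lambda)^2}+\frac{0.36}{1+\Lambda}\Big)d\Lambda\le0.43\,\cB .
\]
By \eqref{lA} and $\Lambda/(1+\Lambda)^2\le\frac14$, the $l$ term contributes at most $\frac{1.91}8(\log\sqrt8)^2\,\Xi\le0.26\,\Xi$.

Adding the contributions, we find
\begin{equation}\label{2x2}
\cB\le0.40\,\cB+0.63\,\cA,\qquad\cA\le0.67\,\cB+0.12\,\cA .
\end{equation}

Now take the suprema over the whole layer, with the weight $e^{\delta\tau}$, and restore the errors and the initial values. Backward characteristics stay in the layer, because its outer boundary is supersonic. All coefficients are continuous, and the characteristics of $\dot A,l,\dot k$ cross the layer in bounded time. So if $L-x_s$ and $\delta_0$ are small, \eqref{2x2} holds with each coefficient increased by at most $0.01$ and with an additional term $O(\eps')$. Since $0.59\cdot0.87>0.64\cdot0.68$, we obtain $\cA+\cB\lesssim\eps'$.

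Thus $\dot A,\dot B,\dot k,\dot\mu,l$ are all $O(\eps'e^{-\delta\tau})$. They determine the $\xi$-derivatives of $\hat p,\hat u,\hat\rho$ and $x$. Integration from the shock gives the bound for $\cD_1$. \qed

\section{A high-order estimate that is uniform in the Mach number}\label{sec:high}

\subsection{Coordinates and statement}
Consider a regular shock solution on $[t_0,t_1]$ with $S>0$, whose data satisfy the hypothesis of Theorem \ref{thm}.

We first continue it to earlier times. By Borel's lemma, choose a front and a state for $t\le t_0$ that have the same Taylor series at $t_0$ as the solution, and that equal the unperturbed solution for $t\le t_0-1$. Multiply $\Upsilon,\varrho-1,u^-,(c^-)^2$ by a nonnegative cutoff in $t$ that equals $1$ for $t\ge t_0$ and $0$ for $t\le t_0-1$. Then add to the state a function independent of $x$, flat at $t_0$, so that \eqref{RH} holds exactly. The Euler equations now hold up to a smooth forcing $F$ supported in $t_0-1\le t\le t_0$. Given $N$, if $N_*$ is large enough, we can arrange that $F$ and the perturbation for $t\le t_0$ are $O(\eta)$ in $C^{N+10}$.

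We use $(\tau,x,z)$ as coordinates, where $\tau=-\log h$, and we write $t=\Theta(\tau,z)$. From now on $\nabla$ and $\Delta$ act in $z$ at fixed $(\tau,x)$. The domain and the shock are
\[
\Omega=\{\Theta\le t_1,\ 0\le x\le L\},\qquad\Sigma=\Omega\cap\{x=0\}.
\]
The front is described by
\[
a=\ell^2/\Theta_\tau=h^\mu S,\qquad b=h^{-\mu}\nabla\Theta,\qquad\ff=(a-1,b).
\]
These satisfy
\begin{equation}\label{ab}
\p_\tau b=\mu b+h\nabla(1/a),\qquad\Delta b=\nabla(\nabla\cdot b).
\end{equation}
With $E=\p_\tau+(1+x)\p_x$, the physical derivatives are
\begin{equation}\label{chain}
\ell^2\p_t=aE-h^\mu\Upsilon_t\p_x,\qquad h\p_y=\p_x,\qquad h\nabla_z=h\nabla-abE-\nabla_z\Upsilon\,\p_x .
\end{equation}

Let $D=\ell^2D_t$ and $\tilde\nabla=h(\p_y,\nabla_z)$. Define $W=(\pi,v,s)$ and $\theta$ by
\[
p=h^\omega e^{\gamma\pi},\qquad u=h^{-\mu}v,\qquad K=h^{\omega-\gamma n}e^s,\qquad c^2=h^{-2\mu}\theta .
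\]
Then $\theta$ is a smooth function of $W$. Up to $F$, the Euler equations are the symmetrizable system
\begin{equation}\label{Wsys}
\begin{aligned}
D\pi+\tilde\nabla\cdot v&=\tfrac\omega\gamma D\tau-\mu v\cdot\tilde\nabla\tau,\\
Dv+\theta\tilde\nabla\pi&=-\mu vD\tau+\tfrac\omega\gamma\theta\tilde\nabla\tau,\\
Ds&=(\omega-\gamma n)D\tau .
\end{aligned}
\end{equation}
The ambient flow enters only through
\[
\PP=\big(h^\mu\Upsilon_t,\ \nabla_z\Upsilon,\ \varrho-1,\ h^\mu u^-,\ h^{2\mu}(c^-)^2\big),
\]
evaluated at the front. By \eqref{RH}, $W|_\Sigma$ is a smooth function of $(\ff,\PP)$, also at $\varsigma=0$. The unperturbed solution is $W=\bar W(x)$, $\ff=0$. A dot denotes the deviation from it.

We use two families of derivatives. The \emph{inner} derivatives are
\[
\p=(\p_\tau,\p_x,h\nabla).
\]
The \emph{outer} derivatives are $Z^\alpha=\p_\tau^i\p_x^j\nabla^k$, with $\alpha=(i,j,k)$; they are always measured with the weight $\ell^{|k|}$. Let $m_0=\max(10,s_0+2)$, and assume that on $\Omega$
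\begin{equation}\label{small}
\ell^{|k|}\big|Z^\alpha(\dot W,\ff)\big|\le\eps\quad(|\alpha|\le m_0),\qquad|\nabla\Theta|\le\eps\ell .
\end{equation}

\begin{prop}\label{prop:high}
There is $\Gamma>0$ with the following property. For every $N$ there are $\eps_N,C_N>0$ such that, if \eqref{small} holds with $\eta\le\eps\le\eps_N$ and $N_*$ is large depending on $N$, then
\[
\sum_{|\alpha|\le N}\big\|h^\Gamma\ell^{|k|}Z^\alpha(\dot W,\ff,\p_\tau a)\big\|_{L^2(\Omega)}\le C_N\eta .
\]
The constants do not depend on $t_1$, and $\Gamma$ does not depend on $N$.
\end{prop}

\subsection{The boundary condition for the pressure}
Let $\Pi=\gamma^{-1}\log p$. We begin with a constant-coefficient computation. In this subsection $M$ is the Mach number behind the shock under consideration.

\begin{lemma}\label{lem:plane}
Linearize the Euler equations about a planar shock at rest, with $\varsigma\ge0$ small and the gas ahead unperturbed. Use units in which the state behind the shock has $\rho=c=1$ and $u=(M,0)$. Let the front be $y=\frac{\gamma+1}2\psi$, and set
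\[
\NN=(1-M^2)\p_y-M\p_t,\qquad\lambda_{1,2}=M\mp\sqrt{M^2-\varsigma},\qquad\lambda_3=1/M .
\]
Then $0\le\lambda_1<\lambda_2<\lambda_3$, and on the front the perturbation of $\Pi$ satisfies
\begin{gather}
\Pi=-2M\psi_t,\qquad\NN\Pi=(1-M^2)\Delta_z\psi-(1+\varsigma)\psi_{tt},\label{pl1}\\
(\NN-\lambda_1\p_t)(\NN-\lambda_2\p_t)\Pi=0,\qquad\prod_{j=1}^3(\NN-\lambda_j\p_t)\,D_t\Pi=0 .\label{pl2}
\end{gather}
\end{lemma}

\begin{proof}
From \eqref{RH},
\[
M^2=\frac{\gamma-1+2\varsigma}{2\gamma-(\gamma-1)\varsigma},\qquad\rho^-\mathfrak m=M,\qquad(1-\varsigma)\mathfrak mM=1-M^2 .
\]
Linearizing \eqref{RH} therefore gives $\Pi=-2M\psi_t$, the normal velocity $u_y=(1+\varsigma)\psi_t$, and the tangential velocity $u_z=\frac{1-M^2}M\nabla_z\psi$. Eliminating $\p_yu_y$ between the pressure equation and the normal momentum equation gives $\NN\Pi=M\nabla_z\cdot u_z-\p_tu_y$. This proves \eqref{pl1}.

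The wave equation for $\Pi$ reads $\NN^2\Pi=\Pi_{tt}-(1-M^2)\Delta_z\Pi$. Substituting \eqref{pl1}, we find $(\NN^2-2M\NN\p_t+\varsigma\p_t^2)\Pi=0$ on the front. This is the first identity in \eqref{pl2}.

Finally, $(1-M^2)D_t=\p_t+M\NN$. So $(\NN-\lambda_3\p_t)D_t$ is a multiple of $M^2\NN^2-\p_t^2$, which acts tangentially on solutions of the wave equation. Applying it to the first identity gives the second.
\end{proof}

At $\varsigma=0$ we have $\lambda_1=0$, and the first factor is the Neumann condition.

We return to the nonlinear problem. On $\Omega$ set
\[
\nu=\frac{\tilde\nabla x}{|\tilde\nabla x|},\qquad\p_\nu=\nu\cdot\tilde\nabla,\qquad V_\nu=\frac{Dx}{|\tilde\nabla x|},\qquad T=D-V_\nu\p_\nu .
\]
The field $T$ is tangent to $\Sigma$. On $\Sigma$ let $M=V_\nu/\sqrt\theta$ and $\NN=\sqrt\theta\,\p_\nu-MD$, and define $\lambda_j$ as in Lemma \ref{lem:plane}. Extend $M$ and $\lambda_j$ to $\Omega$ as functions independent of $x$, and put
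\[
X_j=\sqrt\theta\,\p_\nu-\frac{M+\lambda_j}{1+\lambda_jM}\,D .
\]
On $\Sigma$ we have $(1+\lambda_jM)X_j=\NN-\lambda_jT$. The fields $X_1,X_2,X_3$ are pairwise independent everywhere in $\Omega$.

Write $\Pi[X,X',\dots]$ for the tensor of physical derivatives of $\Pi$ evaluated on the given fields. Thus no derivative falls on their coefficients. Define
\[
Q_1=\Pi[X_2,X_3,D],\quad Q_2=\Pi[X_1,X_3,D],\quad Q_3=\Pi[X_1,X_2,D],\quad Q_0=\Pi[\p_x,\p_x,D].
\]
In the next two lemmas, ``function'' means a smooth function that may also depend on $x$ and on at most four inner derivatives of $\PP$ and $F$.

\begin{lemma}\label{lem:bdry}
On $\Sigma$, $\p^jW$ is a function of $\p^{\le j}\ff$ for $j\le4$. Moreover, $\Pi[X_1,X_2]$ is a function of $\p^{\le1}\ff$, and $X_jQ_j$ is a function of $\p^{\le3}\ff$ for $j=1,2,3$.
\end{lemma}

\begin{proof}
The shock is non-characteristic, so the equations express normal derivatives through tangential ones. With \eqref{RH} this gives the first statement.

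Consider the physical derivatives of order $j\ge1$ of the state at a point of $\Sigma$. They are determined by the equations differentiated $j-1$ times and by \eqref{RH} differentiated $j$ times tangentially. They are affine in the derivatives of order $j+1$ of the front. To find the linear part, discard all terms that involve only lower derivatives of the front and given functions. After a rotation, a Galilean transformation and a change of units, the remaining relations are those of the constant-coefficient problem in Lemma \ref{lem:plane}, with $T$ in the role of $\p_t$.

By \eqref{pl2}, the linear part therefore vanishes for $\Pi[X_1,X_2]$ and for $\Pi[X_1,X_2,X_3,D]$. The difference between $X_jQ_j$ and the latter contains only three derivatives of $\Pi$ and one derivative of the coefficients.
\end{proof}

\subsection{The wave equations}
Let $\Box=\mathsf g^{\iota\kappa}\p_\iota\p_\kappa$ be the principal part of $D^2-\theta\tilde\nabla\cdot\tilde\nabla$, written in inner derivatives. On the unperturbed solution, up to first-order terms,
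\[
\bar\Box=\bar D^2-C^2(\p_x^2+h^2\Delta),\qquad\bar D=\p_\tau+V\p_x .
\]

\begin{lemma}\label{lem:wave}
The quantity $\Box\pi$ is a function of $\p^{\le1}(W,\ff)$. For $j=0,\dots,3$, the quantity $\Box Q_j$ is a function of $\p^{\le4}\pi$, $\p^{\le3}(v,s)$ and $\p^{\le3}\ff$.
\end{lemma}

\begin{proof}
We compute in physical variables and omit $F$. From $D_t\Pi+\dv u=0$ and $D_tu+c^2\nabla_{y,z}\Pi=0$ we get
\[
\Pi[D_t,D_t]-c^2\Delta_{y,z}\Pi=f ,
\]
where $f$ depends on the state and its first derivatives. This proves the first statement.

Both $D_tu$ and $D_tc^2$ involve only first derivatives of $\Pi$. Hence $D_tf$ depends only on first derivatives of the state and second derivatives of $\Pi$. Differentiate the wave equation three times and contract with the fields $X,X',D$ that define $Q_j$. The commutators with the coefficients contain at most four derivatives of $\Pi$ and three derivatives of $(u,c^2)$. The source is $f[X,X',D]$. It equals a second derivative of $D_tf$ plus terms with at most two derivatives of $f$, so it has the same form.

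By \eqref{chain}, a physical derivative of order $j$ involves at most $j-1$ inner derivatives of $\ff$. This completes the proof.
\end{proof}

The second statement is the reason for including $D$ in $Q_j$. Without it, four derivatives of $(v,s)$ would appear.

\subsection{The basic energy inequality}
Fix a smooth nonincreasing cutoff $\chi(x)$ that equals $1$ on a neighborhood of $[0,x_s]$ and vanishes near $L$. For $\alpha=(i,j,k)$ define
\[
\|f\|=\|h^\Gamma\ell^{|k|}f\|_{L^2(\Omega)},\qquad
|f|=\|h^\Gamma\ell^{|k|}f\|_{L^2(\Sigma)},\qquad
[f]=\inf\|\p^{\le1}\tilde f\| .
\]
The infimum is over extensions $\tilde f$ of $f|_\Sigma$ that vanish for $x\ge x_s/2$ and for $t\le t_0-1$. The weight equals $e^{-\Gamma_\alpha\tau}$ with $\Gamma_\alpha=\Gamma+\frac{1+\mu}2|k|\ge\Gamma$. We write $C_0$ for constants that are independent of $N$, $\alpha$ and $\Gamma$.

Let $\|\cdot\|_{\rm top}$ be the weighted $L^2$ norm on $\{\Theta=t_1\}$. For $f$ vanishing in the distant past, integration of $\p_\tau(e^{-2\Gamma_\alpha\tau}f^2)$ gives
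\begin{equation}\label{hardy}
\Gamma_\alpha^2\|f\|^2+\Gamma_\alpha\|f\|^2_{\rm top}\le\|\p_\tau f\|^2 .
\end{equation}
Together with $|f|^2\le2\|\tilde f\|\,\|\p_x\tilde f\|$ and the obvious extensions, this yields
\begin{equation}\label{trace}
|f|\le C_0\Gamma^{-1/2}[f],\qquad[f]\le C_0|\p^{\le1}f|,\qquad[f]\le C_0\|\chi\p^{\le1}f\| .
\end{equation}
In the second inequality only tangential derivatives are meant.

\begin{lemma}\label{lem:energy}
If $\Gamma$ is large, $\eps$ is small, and $Q$ vanishes for $t\le t_0-1$, then for $j=1,2,3$
\[
\Gamma\|\chi\p Q\|\le C_0\big(\|\chi\Box Q\|+[X_jQ]\big).
\]
\end{lemma}

\begin{proof}
Let $Y=D-\zeta(x)V_\nu\p_\nu$, where $0\le\zeta\le1$, $\zeta=1$ near $0$, and $\zeta=0$ for $x\ge x_s/2$. This field is timelike for the acoustic metric, and it equals $T$ on $\Sigma$. The current
\[
J^\iota=2\mathsf g^{\iota\kappa}\p_\kappa Q\,YQ-Y^\iota\mathsf g(\p Q,\p Q)
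\]
satisfies $\p_\iota J^\iota=2\Box Q\,YQ+O(|\p Q|^2)$. Its contractions with $d\tau$ and $dt$ are positive definite, and so is $J^x$ on the support of $\chi'$. On $\Sigma$,
\[
-J^x=2\sqrt\theta\,|\tilde\nabla x|\,\NN Q\,TQ,\qquad
\NN Q\,TQ=\lambda_j(TQ)^2+(1+\lambda_jM)X_jQ\,TQ .
\]
Multiply by $\chi^2e^{-2\Gamma_\alpha\tau}$ and integrate. Since $\lambda_j\ge0$, for large $\Gamma$ we get
\[
\Gamma_\alpha\|\chi\p Q\|^2+\|\chi\p Q\|^2_{\rm top}
\le C_0\|\chi\Box Q\|\,\|\chi\p Q\|+C_0\Big|\int_\Sigma e^{-2\Gamma_\alpha\tau}f\,TQ\Big| ,
\]
where $[f]\le C_0[X_jQ]$.

Extend $T|_\Sigma$ independently of $x$. Write the last integral as $-\int_\Omega e^{-2\Gamma_\alpha\tau}\p_x(\tilde f\,TQ)$, and integrate $T$ by parts in the term $\tilde f\,T\p_xQ$. By \eqref{hardy}, the result is at most
\[
C_0[f]\big(\|\chi\p Q\|+\Gamma_\alpha^{-1/2}\|\chi\p Q\|_{\rm top}\big).
\]
The lemma follows from the Cauchy--Schwarz inequality.
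\end{proof}

We also need elliptic estimates on the slices $t=\text{const}$. The fields $\nabla'=h\nabla-ab\,\p_\tau$ are tangent to these slices and commute with $\p_x$. Let $\Delta'=\nabla'\cdot\nabla'$.

\begin{lemma}\label{lem:ell}
If $\eps\Gamma_\alpha$ is small, then for functions vanishing for $t\le t_0-1$,
\[
\|\chi(\nabla')^{\le2}f\|\le C_0\|\chi(1-\Delta')f\|,\qquad[(\nabla')^2f]\le C_0[(1-\Delta')f].
\]
\end{lemma}

\begin{proof}
In the weighted space, the adjoint of $\nabla'$ is $-\nabla'+O(\eps\Gamma_\alpha)$, with no boundary terms. Also $[\nabla'_i,\nabla'_j]=O(\eps)\nabla'$. Two integrations by parts give the first estimate, with or without $\chi$.

For the second, take an extension of $(1-\Delta')f$ and apply $(1-\Delta')^{-1}$ on each torus $\{t,x\ \text{fixed}\}$. This gives an extension $\tilde f$ of $f$. We have
\[
[\p,\Delta']\tilde f=O(1)(\nabla')^{\le2}\tilde f+O(\eps)(\nabla')^{\le1}\p\tilde f .
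\]
So the first estimate, applied to $\tilde f$ and to $\p\tilde f$, bounds $\|\p^{\le1}(\nabla')^2\tilde f\|$.
\end{proof}

\subsection{Commutators and nonlinear terms}
Fix $N$, and define
\[
\cE_\alpha=\|\chi\p^{\le4}Z^\alpha\dot\pi\|+\|\p^{\le3}Z^\alpha\dot W\|+[\p^{\le3}Z^\alpha\ff],\qquad
\cE=\sum_{|\alpha|\le N}\cE_\alpha .
\]
Each $\cE_\alpha$ carries its own weight. Order the indices lexicographically by $(|\alpha|,j,i)$, and denote this order by $\prec$. We write $\cR_\alpha$ for any quantity bounded by
\[
C_{N,\Gamma}\Big(\eta+\eps\cE+\sum_{\alpha'\prec\alpha}\cE_{\alpha'}\Big).
\]
When $Z^\alpha$ is applied to the identities above, the resulting terms are handled by three rules.

\smallskip
\emph{(R1) Linear terms.} Since $h\lesssim\ell$ on the support of the perturbation, an inner derivative may be counted as an outer one. The coefficients of the unperturbed problem depend only on $x$, apart from the factor $h$ in $h\nabla$. So commuting $Z^\alpha$ with these operators either lowers $|\alpha|$, or trades an outer $\p_\tau$ for $\nabla$, or trades an outer $\p_x$ for $\p_\tau$ or $\nabla$. Such terms are $\cR_\alpha$. The only exception occurs for $j\ge1$, when $\p_x$ falls on the coefficient of the highest normal derivative. All remaining linear terms carry the full operator $Z^\alpha$, with coefficients bounded by $C_0$.

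\smallskip
\emph{(R2) Nonlinear terms.} Cover $\Omega$, with bounded overlap, by its intersections with boxes of size $1$ in $\tau$ and $\ell$ in $z$. After rescaling $z$, these are uniformly Lipschitz domains, by the second bound in \eqref{small}. The weights are comparable on each box.

Consider a term that is at least quadratic in the perturbation. If one factor has the highest order occurring in $\cE$, we bound the other factors by \eqref{small}. In the bulk estimates, the factor $\p^4Z^\alpha\dot\pi$ with $|\alpha|=N$ always comes with $\chi$. If no factor has the highest order, we apply the Gagliardo--Nirenberg--Moser inequalities on each box, in the outer derivatives. Either way the term is at most $C_{N,\Gamma}\,\eps\cE$.

The same holds in the norm $[\cdot]$. For terms with a factor of highest order, we use that multiplication by a $C^1$ function is bounded. For the others we use the first two inequalities in \eqref{trace}.

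\smallskip
\emph{(R3) Given functions.} The forcing $F$ contributes $C_{N,\Gamma}\,\eta$. The parameter $\PP$ is a function of $(\Theta,\tau,z)$ whose derivatives are $O(\eta)$. Scaled derivatives of $\Theta$ are bounded multiples of $1/a$ and $b$. So each derivative of $\PP$ involves one derivative fewer of $\ff$, and $\PP$ contributes $C_{N,\Gamma}\,\eta(1+\cE)$.

\subsection{Proof of Proposition \ref{prop:high}}
We show that $\cE_\alpha\le\cR_\alpha$ for every $|\alpha|\le N$. Induction along $\prec$ then gives $\cE\le C_{N,\Gamma}(\eta+\eps\cE)$. Since $\cE$ is finite, the proposition follows for small $\eps$.

\paragraph{Tangential derivatives: $j=0$.}
Write $\cS$ for any quantity bounded by $C_0\Gamma^{-1/2}\cE_\alpha+\cR_\alpha$. We prove that $\cE_\alpha\le\cS$. This suffices once $\Gamma$ is large compared with $C_0^2$, a condition that does not involve $N$.

\emph{Step 1: Three derivatives of $W$.} By \eqref{trace},
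\[
|\p^{\le3}Z^\alpha\ff|+[\p^{\le2}Z^\alpha\ff]\le\cS .
\]
By Lemma \ref{lem:bdry}, also $|\p^{\le3}Z^\alpha\dot W|\le\cS$. Apply $\p^{\le3}Z^\alpha$ to \eqref{Wsys} and use the standard symmetric hyperbolic energy estimate. The fluxes through $x=L$ and $t=t_1$ have the good sign, and the flux through $\Sigma$ has just been bounded. Hence
\begin{equation}\label{step1}
\|\p^{\le3}Z^\alpha\dot W\|\le\cS .
\end{equation}

\emph{Step 2: The quantities $Q_l$.} By Lemmas \ref{lem:bdry} and \ref{lem:wave} and the rules (R1)--(R3), for $l=1,2,3$,
\[
\|\chi\Box Z^\alpha\dot Q_l\|+[X_lZ^\alpha\dot Q_l]\le C_0\cE_\alpha+\cR_\alpha .
\]
Lemma \ref{lem:energy} gives $\|\chi\p Z^\alpha\dot Q_l\|\le\cS$.

Let $\varpi=Z^\alpha\dot\pi$. The linear part of $\dot Q_1$ is $\bar X_2\bar X_3\bar D\dot\pi$ plus terms with at most two derivatives of $(\dot W,\ff)$, and similarly for $\dot Q_2,\dot Q_3$. The three products $\bar X_l\bar X_{l'}$ span the second-order operators in $(\p_\tau,\p_x)$. Using \eqref{step1} for the lower-order terms, we obtain
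\begin{equation}\label{step2}
\|\chi\p\,\p_*^2\bar D\varpi\|\le\cS,\qquad\p_*\in\{\p_\tau,\p_x\}.
\end{equation}

\emph{Step 3: Four derivatives of the pressure.} In an expression with at most four derivatives of $\varpi$, replacing $h\nabla$ by $\nabla'$ costs only $C\eps\cE$. We do this without further comment.

The first part of Lemma \ref{lem:wave} and \eqref{step1} give $\|\chi\p^2\bar\Box\varpi\|\le\cS$. With \eqref{step2}, this bounds $\chi\p\Delta'\bar D\varpi$. Every third-order derivative contains two factors $\p_*$ or two factors $\nabla'$. So Lemma \ref{lem:ell}, followed by the wave equation again, gives
\begin{equation}\label{step3}
\|\chi\p^3\bar D\varpi\|+\|\chi\p^2(\p_x^2+\Delta')\varpi\|\le\cS .
\end{equation}

On $\Sigma$, the operator $\bar X_1\bar X_2$ equals $C^2\p_x^2$ plus a first-order operator applied to $\bar D$. Combine the statement about $\Pi[X_1,X_2]$ in Lemma \ref{lem:bdry} with the wave equation. This expresses $h^2\Delta\dot\pi$ on $\Sigma$ linearly through $\p\bar D\dot\pi$ and $\p^{\le1}\ff$, up to terms covered by (R2) and (R3). For $w=\nabla'\Delta'\varpi$ we deduce $[w]\le\cS$, by \eqref{step3} and Step 1.

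In the interior, \eqref{step3} gives
\[
(\p_x^2+\Delta')w=\nabla'f_1+f_2,\qquad\|\chi f_1\|+\|\chi f_2\|\le\cS .
\]
Let $\tilde w$ be an extension of $w|_\Sigma$ with $\|\p^{\le1}\tilde w\|\le\cS$. Multiply the equation by $\chi^2(w-\tilde w)$ and the weight, and integrate by parts. The terms with $\chi'$ contain only $w$, which is bounded by \eqref{step1}. We obtain $\|\chi(\p_x,\nabla')w\|\le\cS$.

By Lemma \ref{lem:ell}, this controls $(\nabla')^4\varpi$ and $\p_x(\nabla')^3\varpi$. The second term in \eqref{step3} then controls the derivatives with more factors $\p_x$. Finally, $\p_\tau=\bar D-V\p_x$ gives those containing $\p_\tau$. Thus
\[
\|\chi\p^{\le4}\varpi\|\le\cS .
\]

\emph{Step 4: The front.} On $\Sigma$, the linear part of \eqref{RH} gives $\dot\pi=\frac2\gamma(a-1)$. By \eqref{trace} and Step 3, $[\p^3Z^\alpha a]\le\cS$. The first identity in \eqref{ab} then gives $[\p^2\p_\tau Z^\alpha b]\le\cS$.

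The second identity in \eqref{pl1} expresses $h\nabla\cdot b$ linearly through $\p\dot\pi$, $\p_\tau a$ and $\ff$, up to terms covered by (R2) and (R3). Hence $[\p^2Z^\alpha(h\nabla\cdot b)]\le\cS$. The second identity in \eqref{ab} and Lemma \ref{lem:ell}, applied to $h\nabla Z^\alpha b$, give $[(h\nabla)^3Z^\alpha b]\le\cS$. This completes the case $j=0$.

\paragraph{Normal derivatives: $j\ge1$.}
Now $Z^\alpha\ff=0$. Counting one outer $\p_x$ as inner gives $\|\chi\p^{\le3}Z^\alpha\dot\pi\|\le\cR_\alpha$. Since $V>0$, the last two equations of \eqref{Wsys} express $\p_x(v,s)$ through tangential derivatives of $(v,s)$ and first derivatives of $\pi$. By (R1),
\[
\|\chi\p^{\le3}Z^\alpha\dot W\|\le\cR_\alpha .
\]

To remove $\chi$, use the symmetric hyperbolic estimate in the supersonic region. Insert a cutoff whose derivative is supported where $\chi=1$, and the extra weight $e^{-\kappa_Nx}$. All characteristic speeds are positive in this region. So for large $\kappa_N$ the weight absorbs the exceptional commutators in (R1). Thus $\|\p^{\le3}Z^\alpha\dot W\|\le\cR_\alpha$.

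If one of the four inner derivatives in $\p^4Z^\alpha\dot\pi$ is tangential, we exchange it with an outer $\p_x$, and the term is $\cR_\alpha$. Only $\p_x^4Z^\alpha\dot\pi$ remains. On $[0,x_1]$, for any fixed $x_1<x_s$, it is $\cR_\alpha$ by the wave equation for $\pi$, because $V^2-C^2\ne0$ there.

Choose a cutoff $\zeta_1$ that equals $1$ on a neighborhood of $[x_s,L]$ and is supported where $x>0$ and $(V^2-C^2)'>0$. Let $R=Z^\alpha\dot Q_0$. In the norm $\|\chi\cdot\|$ we have $\p_xR=V\p_x^4Z^\alpha\dot\pi+\cR_\alpha$, and the tangential derivatives of $R$ are $\cR_\alpha$. Lemma \ref{lem:wave} and (R1) give
\[
\Box R+j(V^2-C^2)'\p_xR=f,\qquad\|\chi f\|\le C_0\|\chi\p_xR\|+\cR_\alpha .
\]
Repeat the proof of Lemma \ref{lem:energy} with $Y=D$ and the cutoff $\zeta_1\chi$. There is no boundary term on $\Sigma$. The terms with $\zeta_1'$ are supported in the subsonic region, where they are already controlled. The new term contributes $2j(V^2-C^2)'V(\p_xR)^2$, which has the good sign, and a cross term with $\p_\tau R$ that is handled by Cauchy--Schwarz. Hence
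\[
\Gamma\|\zeta_1\chi\p R\|\le C_0\|\zeta_1\chi\p R\|+\cR_\alpha .
\]
For $\Gamma\ge2C_0$ this gives $\cE_\alpha\le\cR_\alpha$. \qed

\section{From the estimates to the blowup}\label{sec:proof}
Let $\mu,L,\delta_0$ be given by Proposition \ref{prop:1d}, and $\Gamma$ by Proposition \ref{prop:high}. Fix
\[
0<\delta<\min\big(\delta_0,\ \mu,\ \tfrac{1-\mu}2\big).
\]
Choose $N$ so large that $\vartheta=(m_0+5)/N$ satisfies $\vartheta(\Gamma+1+\delta)\le\delta/2$. Then choose $N_*$, and assume without loss of generality that $\eps\le\eps_N$ is small. The number $\eta$ is chosen last.

Let $\cD$ be the vector formed by the three differences in \eqref{univ} and by $\p_\tau\log a$. The last entry is the quantity $\hat\mu-\mu$ of Section \ref{sec:ss}.

\begin{prop}\label{prop:boot}
Suppose that a regular shock solution on $[t_0,t_1]$ satisfies \eqref{small} and $|\cD|\le\eps h^\delta$. If $\eta$ is small enough, independently of $t_1$, then the same bounds hold with $\eps$ replaced by a quantity that tends to $0$ with $\eta$.
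\end{prop}

In the proof, ``scaled derivatives'' are the operators $\ell^{|k|}Z^\alpha$. For $t\le t_0$ all perturbations are $O(\eta)$ by construction.

\subsection{Interpolation}
The vector $\cD$ is a smooth function of $x$ and of $(\dot W,\ff,\p_\tau a,\PP,\varrho_0-1)$, and it vanishes when the latter quantities do. Consider one of the boxes in (R2), rescaled to unit size. The rescaling costs a factor $\ell^{-(d-1)/2}\lesssim h^{-1}$ in $L^2$. By Proposition \ref{prop:high} and Moser's inequality,
\[
\|\cD\|_{H^N}\lesssim\eta h^{-\Gamma-1},\qquad\|\cD\|_{L^2}\lesssim h^\delta .
\]
Interpolation and Sobolev embedding give
\begin{equation}\label{interp}
\ell^{|k|}|Z^\alpha\cD|\lesssim\eta^\vartheta h^{\delta/2},\qquad|\alpha|\le m_0+2 .
\end{equation}

\subsection{The shape of the front}
Lines of constant $z$ stay in $\Omega$ when followed into the past. Integrating \eqref{interp} for $\p_\tau\log a$ along them, we get
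\[
|\log a|\lesssim\eta^\vartheta,\qquad
|\nabla^k\log a|\lesssim\eta^\vartheta\ell^{-|k|}h^{\delta/2}\quad(1\le|k|\le m_0+2).
\]
Since $\Theta_\tau=\ell^2/a$, a second integration gives
\begin{equation}\label{hess}
|\nabla^k\Theta|\le C_1\eta^\vartheta\ell^{2-|k|},\qquad2\le|k|\le m_0+2 .
\end{equation}
For $|k|=2$ the integral converges because of the factor $h^{\delta/2}$. For $|k|=1$ the same integration gives only a bound by a constant, and a different argument is needed.

\begin{lemma}\label{lem:slope}
On $\Omega$ we have $|\nabla\Theta|\lesssim\eta^{\vartheta/2}\ell$.
\end{lemma}

\begin{proof}
The solution is regular up to time $t_1$, so $h(t_1,z)>0$ for every $z$. Each line of constant $z$ therefore reaches $\Theta=t_1$ at a finite value of $\tau$. Hence, at every point of $\Omega$,
\begin{equation}\label{remain}
0\le t_1-\Theta(\tau,z)\le\int_\tau^\infty2e^{-(1+\mu)\tau'}d\tau'\le2\ell^2 .
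\end{equation}

By \eqref{hess}, the Hessian of $\Theta$ in $z$ has norm at most some $H\simeq\eta^\vartheta$ on $\Omega$. Fix a point $(\tau,z)$, and let $P=|\nabla\Theta(\tau,z)|$. Keeping $\tau$ fixed, move from $z$ along a straight line in the direction $-\nabla\Theta(\tau,z)$, for a distance $P/H$. As long as the segment lies in $\Omega$, the Hessian bound shows that $\Theta$ decreases along it. So the whole segment lies in $\Omega$, and at its endpoint $\Theta\le t_1-P^2/(2H)$. By \eqref{remain}, $P^2\le4H\ell^2$.
\end{proof}

Recall that $b=(h/\ell)\,\nabla\Theta/\ell$ and $h/\ell=h^{\frac{1-\mu}2}$. Lemma \ref{lem:slope}, \eqref{hess} and the bounds for $a$ give
\begin{equation}\label{bbound}
\ell^{|k|}|Z^\alpha b|\lesssim\eta^{\vartheta/2}h^{\frac{1-\mu}2},\qquad|\alpha|\le m_0+1 .
\end{equation}
The perturbation $\dot W$ is a smooth function of $x$ and $(\cD,a-1,\PP,\varrho_0-1)$ that vanishes with the latter quantities. So \eqref{small} holds with $\eps$ replaced by $O(\eta^{\vartheta/2})$.

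\subsection{Proof of Proposition \ref{prop:boot}}
It remains to improve the bound for $\cD$. Fix $z$, and set
\[
\hat\rho=\frac\rho{\varrho_0h^n},\qquad
\hat u=\frac{u\cdot\ee}S,\qquad
\hat p=\frac{|\ee|^2p}{\varrho_0h^nS^2},\qquad
\hat w=\frac1S\Big(u-\frac{(u\cdot\ee)\ee}{|\ee|^2}\Big).
\]
By \eqref{chain},
\[
\tilde\nabla=\ee\,\p_x+(0,\,h\nabla-abE),\qquad\frac hS\p_t=E-\frac{\Upsilon_t}S\p_x .
\]
Substitute these formulas in \eqref{euler} and \eqref{RH}. For $t\ge t_0$, the functions $(\hat\rho,\hat u,\hat p)$ and $\hat\mu=\mu+\p_\tau\log a$ satisfy \eqref{hat}, and
\[
(\hat D+\hat\mu)\hat w=0,\qquad\hat w|_{x=0}=0,
\]
all up to errors of three kinds.
\begin{itemize}
\item Terms containing $h\nabla$ applied to $W$ or $a$. These are $O(\eta^{\vartheta/2}h/\ell)$, because the profile does not depend on $z$.
\item Terms containing $b$. These are bounded by \eqref{bbound}.
\item Terms containing $\Upsilon_t/S$, $u^-/S$, $\varsigma$, $\varrho-\varrho_0$, or a derivative of $\ee$ or $\varrho_0$. These are $O(\eta h^\mu)$. For the last type we use that the length scale is $h$ and the time scale is $h^{1+\mu}$.
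\end{itemize}
The same bounds hold for two derivatives of the errors in $(\tau,x)$. By the choice of $\delta$, the errors are $O(\eta^{\vartheta/2}e^{-\delta\tau})$.

Together with \eqref{interp}, this verifies the hypotheses of part 2 of Proposition \ref{prop:1d}, with $\eps'\simeq\eta^{\vartheta/2}$. The characteristics of $\hat D$ cross the layer in bounded time, so also $|\hat w|\lesssim\eta^{\vartheta/2}e^{-\delta\tau}$. Therefore $|\cD|\lesssim\eta^{\vartheta/2}h^\delta$, uniformly in $z$ and $t_1$. \qed

\subsection{Proof of Theorem \ref{thm}}
Extend the data smoothly past $x=L$ and apply (LT). The restriction of the solution to the layer is unique and independent of the extension, because $x=L$ is an outflow boundary. For $t_1$ close to $t_0$, the hypotheses of Proposition \ref{prop:boot} hold. Let $T_*$ be the supremum of the times $t_1\le1$ up to which a regular shock solution exists and satisfies them. By Proposition \ref{prop:boot}, the improved bounds hold on $[t_0,T_*)$.

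We have $\p_t(h^{1+\mu})=-(1+\mu)a$, and $a\to1$ uniformly as $\eta\to0$. Since $h>0$, it follows that $T_*\le o(1)$ as $\eta\to0$. Suppose that $h$ were bounded below on $[t_0,T_*)$. Then \eqref{small} would bound the front and the state in $C^{s_0}$, while density, pressure and shock strength would stay bounded below. We could apply (LT) again at a time close to $T_*$, and the hypotheses of Proposition \ref{prop:boot} would persist past $T_*$. This is impossible, so $\min_zh\to0$ as $t\uparrow T_*$. In particular $|T_*|\le\eps$.

Since $a=h^\mu S$ and $\nabla_zh=ab$, part 1 follows from the bound for $a$ and from \eqref{bbound}. Part 2 follows from the bound for $\cD$.

The functions $h(t,\cdot)$ decrease in $t$ and are uniformly Lipschitz. They therefore converge uniformly, and the limit has a nonempty zero set $\mathcal K$. For $z\in\mathcal K$, the function $a(\tau,z)$ converges as $\tau\to\infty$, because $|\p_\tau\log a|\le\eps e^{-\delta\tau}$. Integrating $\p_t(h^{1+\mu})=-(1+\mu)a$ up to $T_*$ proves part 3.

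The same integration gives $h^{1+\mu}\gtrsim T_*-t$ for every $z$. Hence $\min_zh\simeq(T_*-t)^{1/(1+\mu)}$. By \eqref{univ}, we have $c\simeq S\simeq h^{-\mu}$ and $|u|\lesssim S$ in the layer, and $|u|\simeq S$ on the front. This proves part 4. \qed

\begin{thebibliography}{99}
\small
\bibitem{BT} A. Blokhin, Y. Trakhinin, Stability of strong discontinuities in fluids and MHD, in \emph{Handbook of Mathematical Fluid Dynamics} I, North-Holland, 2002.
\bibitem{Bru} K. V. Brushlinskii, Instability of a convergent spherical shock wave, \emph{USSR Comput. Math. Math. Phys.} 22 (1982), 193--205.
\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, \emph{Forum Math. Pi} 13 (2025), e6.
\bibitem{BSV} T. Buckmaster, S. Shkoller, V. Vicol, Shock formation and vorticity creation for 3d Euler, arXiv:2006.14789.
\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, Non-radial implosion for compressible Euler and Navier--Stokes in $\T^3$ and $\R^3$, arXiv:2310.05325.
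\bibitem{CYZ} G. Chen, R. Young, Q. Zhang, Shock formation in the compressible Euler equations and related systems, \emph{J. Hyperbolic Differ. Equ.} 10 (2013).
\bibitem{ChSV} J. Chen, S. Shkoller, V. Vicol, Smooth and stable Euler implosions, arXiv:2605.00808.
\bibitem{Che} R. A. Chevalier, The stability of an accelerating shock wave in an exponential atmosphere, \emph{Astrophys. J.} 359 (1990).
\bibitem{Chr} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, EMS, 2007.
\bibitem{Cia} G. Cialdea, Nonlinear stability of the Guderley imploding shock wave in radial symmetry, arXiv:2610.01690.
\bibitem{CSV} G. Cialdea, S. Shkoller, V. Vicol, Classical Euler flows generate the strong Guderley imploding shock wave, arXiv:2510.19688.
\bibitem{CRS} S. Cicortas, I. Rodnianski, E. Sandine, Instability of self-similar implosions for the compressible Euler equations, arXiv:2611.07762.
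\bibitem{CS} D. Coutand, S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, \emph{Arch. Ration. Mech. Anal.} 206 (2012).
\bibitem{DR} M. Dafermos, I. Rodnianski, Lectures on black holes and linear waves, \emph{Clay Math. Proc.} 17 (2013).
\bibitem{FRS} G. Fournodavlos, I. Rodnianski, J. Speck, Stable Big Bang formation for Einstein's equations: the complete sub-critical regime, \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{GF} G. M. Gandel'man, D. A. Frank-Kamenetskii, Shock wave emergence at a stellar surface, \emph{Soviet Phys. Dokl.} 1 (1956).
\bibitem{GBB} J. H. Gardner, D. L. Book, I. B. Bernstein, Stability of imploding shocks in the CCW approximation, \emph{J. Fluid Mech.} 114 (1982).
\bibitem{Gla} G. Glaeser, Racine carr\'ee d'une fonction diff\'erentiable, \emph{Ann. Inst. Fourier} 13 (1963).
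\bibitem{Gud} G. Guderley, Starke kugelige und zylindrische Verdichtungsst\"osse in der N\"ahe des Kugelmittelpunktes bzw. der Zylinderachse, \emph{Luftfahrtforschung} 19 (1942).
\bibitem{Hig} R. L. Higdon, Absorbing boundary conditions for difference approximations to the multi-dimensional wave equation, \emph{Math. Comp.} 47 (1986).
\bibitem{JLS} J. Jang, J. Liu, M. Schrecker, On self-similar converging shock waves, arXiv:2310.18483.
\bibitem{JM} J. Jang, N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, \emph{Comm. Pure App.\ Math.} 68 (2015).
\bibitem{Maj} A. Majda, The stability of multidimensional shock fronts, and The existence of multidimensional shock fronts, \emph{Mem. Amer. Math. Soc.} 275 and 281 (1983).
\bibitem{MLR} C. D. Matzner, Y. Levin, S. Ro, Oblique shock breakout in supernovae and gamma-ray bursts I, \emph{Astrophys. J.} 779 (2013).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, \emph{Ann. of Math.} 196 (2022).
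\bibitem{MRRS2} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid II, \emph{Ann. of Math.} 196 (2022).
\bibitem{Met} G. M\'etivier, Stability of multidimensional shocks, in \emph{Advances in the Theory of Shock Waves}, Birkh\"auser, 2001.
\bibitem{Sak} A. Sakurai, On the problem of a shock wave arriving at the edge of a gas, \emph{Comm. Pure Appl. Math.} 13 (1960), 353--370.
\bibitem{Zab} E. I. Zababakhin, I. E. Zababakhin, \emph{Unlimited Cumulation Phenomena}, Nauka, Moscow, 1990.
\bibitem{ZR} Ya. B. Zel'dovich, Yu. P. Raizer, \emph{Physics of Shock Waves and High-Temperature Hydrodynamic Phenomena}, Vol. II, Academic Press, 1967.
\end{thebibliography}

\end{document}
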